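\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmprime}{Theorem 1.1$'$}
\numberwithin{equation}{section}

\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nd}{nd}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}
\title{The exponential base in the uniform Mordell--Lang theorem}
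\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a subvariety of dimension $m$ and degree $d$ in an abelian variety $A$ of dimension $g$. Gao, Ge and K\"uhne proved that the points of $X$ in a group of rank $r$ are covered by $c(g,d)^{1+r}$ cosets contained in $X$. We refine this bound by showing that the rank carried by sufficiently large simple factors of $A$ enters with an explicit base, independent of $d$. If $A$ has Picard number one and $X\ne A$, any base larger than $\sqrt{g/(g-m)}$ works. This number is at most $\sqrt2$ for $m\le g/2$ and tends to $1$ as $m/g\to0$. We also prove that, for every $A$ and $X$ over $\Qbar$, the heights of the points of the group lying on $X$ outside its Ueno locus occupy a number of dyadic intervals that is polynomial in $r$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field $F$ of characteristic $0$, and let $L$ be an ample line bundle on $A$. Subvarieties are closed and irreducible, and a \emph{coset} is a translate of an abelian subvariety.

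For a simple abelian variety $B$, let $\nd(B)$ be the least numerical dimension of a non-zero nef class in $\NS(B)_\RR$. Over $\mathbb C$, it is the least rank of a non-zero semipositive Hermitian form in $\NS(B)_\RR$. Thus $\nd(B)=\dim B$ if $B$ has Picard number one, for instance if $\End(B)=\mathbb Z$. For an integer $\kappa$, let $A_\kappa\subseteq A$ be the sum of the simple abelian subvarieties $B$ with $\nd(B)\ge\kappa$. Our main result is the following.

\begin{thm}\label{ThmMain}
For all $g,d\ge1$ and $\varepsilon>0$ there is a constant $c=c(g,d,\varepsilon)$ such that the following holds. Let $X\subseteq A$ be a subvariety of dimension $m$ with $\deg_LX\le d$, and let $\kappa>m$ be an integer. Let $\Gamma\subseteq A(F)$ be a subgroup of finite rank $r$, and let $r_1$ be the rank of its image in $A/A_\kappa$. Then $X(F)\cap\Gamma$ is covered by at most
\begin{equation}\label{EqMain}
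c^{1+r_1}\left(\sqrt{\frac{\kappa}{\kappa-m}}+\varepsilon\right)^{r}
\end{equation}
cosets contained in $X$.
\end{thm}

In the generic case we can take $\kappa=g$ and $r_1=0$.

\begin{cor}\label{CorMain}
If $A$ has Picard number one and $X\ne A$, then
\[
\#\,X(F)\cap\Gamma\le c(g,d,\varepsilon)\left(\sqrt{\frac{\dim A}{\operatorname{codim}X}}+\varepsilon\right)^{\rk\Gamma}.
\]
\end{cor}

That finitely many cosets suffice is the Mordell--Lang conjecture, whose proof was completed by Faltings \cite{Fa91,Fa94} using a method of Vojta \cite{Vo}. R\'emond \cite{Re1,Re2} bounded their number in terms of $g$, $d$, $r$ and the height of $A$. Following work on curves by Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Ku}, Gao, Ge and K\"uhne \cite[Thm.~1.1]{GGK} obtained the uniform bound $c(g,d)^{1+r}$. This is the case $\kappa>g$ of Theorem~\ref{ThmMain}, and we use it in the proof. Han, Luo and Yu \cite{HLY} extended it to semiabelian varieties. In these results the base of the exponential depends on the degree. For a curve of genus $g$ in its Jacobian, Yu, Yuan and Zhou \cite{YYZ} proved the bound $10^{13}g^8(1+3\log g/g)^r$, which answers the question of Gao and Habegger whether the base can tend to $1$. Corollary~\ref{CorMain} gives a base tending to $1$ for subvarieties of any dimension and degree: for $m\le g/2$ we have $\sqrt{g/(g-m)}=1+m/(2g)+O(m^2/g^2)$.

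One would like a bound $c(g,d,\varepsilon)(1+\varepsilon)^r$ for all $A$ and $X$. We do not prove this. Theorem~\ref{ThmMain} gives no gain over \cite{GGK} when every simple factor $B$ of $A$ has $\nd(B)\le m$, as for powers of an elliptic curve. Its constant $c$ is not explicit.

\subsection{Points outside the Ueno locus}
Let $X^\circ$ be the set of points of $X$ that lie on no positive-dimensional coset contained in $X$. It is Zariski open, and its complement is the \emph{Ueno locus}. We deduce Theorem~\ref{ThmMain} from the following statement.

\begin{thmprime}
In the situation of Theorem~\ref{ThmMain}, the cardinality of $X^\circ(F)\cap\Gamma$ is at most \eqref{EqMain}.
\end{thmprime}

\subsection{The distribution of heights}
Vojta's inequality compares points in a narrow cone of $\Gamma\otimes\RR$, and exponentially many cones are needed to cover this space. We cannot afford this loss, and we replace the cones by the next theorem. It needs no hypothesis on the simple factors of $A$.

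\begin{thm}\label{ThmScales}
Let $F=\Qbar$, let $L$ be symmetric, and let $X$, $m$, $d$, $\Gamma$, $r$ be as above. The N\'eron--Tate heights $\hh_L(P)$ of the points $P\in X^\circ(\Qbar)\cap\Gamma$ lie in at most
\[
c(g,d)\,(1+r)^{4m+1}
\]
intervals of the form $[H,2H]$ with $H\ge0$.
\end{thm}

If $X^\circ$ is infinite, then $r$ intervals may be needed, since $\Gamma$ can be generated by any $r$ points of $X^\circ$. So the growth in $r$ is of the right kind, although we make no claim about the exponent.

\subsection{Ideas of the proof}
For Theorem~\ref{ThmScales} we run Vojta's method with up to $gr$ points at once. They satisfy approximate linear relations because $\Gamma$ has rank $r$, whatever their directions. A determinant identity bounds the volume of the resulting line bundle from below. The remaining steps follow Faltings and R\'emond, with Yuan's bigness theorem in place of Siegel's lemma, as in \cite{YuV,YYZ,HLY}. By a pigeonhole argument the usual descent through products of subvarieties is shortened to $m$ steps, which keeps the bound polynomial.

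Points of comparable height are then counted with the quadratic function $f_Y(u)=\hh(Y-u)$ attached to a subvariety $Y$. Its growth in $u$ also underlies the ``extra term'' in the Bogomolov-type theorems of \cite{Yu21,HLY}. A covering argument would lose an exponential factor at each of $m$ successive drops of dimension. Instead we observe a random point $P$ through Gaussian noise of size $t^{-1/2}$ and let $t$ grow. We show that the information gained about $P$ is at most about $r/2$ times the increase of the logarithm of
\[
\Phi(P,t)=\inf_{Y\subseteq X}\Bigl(1-\frac{\dim Y}{\kappa}+t f_Y(P)\Bigr).
\]
As $\Phi$ stays between $1-m/\kappa$ and $1$, this produces the base in \eqref{EqMain}. The key point is that $Y$ need not contain $P$. Zhang's theorem on successive minima then shows that a nearly optimal $Y$ is determined by the noisy observation, up to boundedly many choices. The use of incremental Gaussian observations is borrowed from information theory \cite{GSV} and stochastic localization \cite{El}.

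\subsection{Outline of the article}
In \S\ref{SecPrelim} we collect facts on heights and study $f_Y$. In \S\ref{SecZhang} we prove a uniform form of Zhang's inequality. The Vojta inequality is proved in \S\ref{SecVojta}, and Theorem~\ref{ThmScales} in \S\ref{SecScales}. In \S\ref{SecNoise} we recover subvarieties from noisy points, and in \S\ref{SecMain} we prove Theorem~\ref{ThmMain}.

\section{Preliminaries on heights}\label{SecPrelim}

We work over $\Qbar\subseteq\mathbb C$ until \S\ref{SubsecEnd}. We replace $L$ by $(L\otimes[-1]^*L)^{\otimes2}$, which multiplies degrees by at most $4^g$. Then $L$ is symmetric, very ample and normally generated. Put
\[
l=\deg_LA,\qquad h_A=\max\{1,h_{\mathrm{Fal}}(A)\}.
\]
Constants may always depend on $g$ and $l$. If $X$ \emph{generates} $A$, meaning that $X-X$ lies in no proper abelian subvariety, then $l$ is bounded in terms of $g$ and $\deg X$ by \cite[Lem.~2.5]{GGK}.

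\subsection{Projective and canonical heights}
A sum $\sum_v$ runs over the places of a sufficiently large number field $K$, with weights $[K_v:\QQ_v]/[K:\QQ]$. The \emph{standard} metrics on $\mathcal O(1)$ and the heights $h$ of points and polynomials are defined with maximum norms.

\begin{lemma}\label{LemEmbed}
There are an embedding $A\subseteq\PP^N$ by $H^0(A,L)$ and numbers $b_v\ge0$, almost all zero, with $\sum_vb_v\ll h_A$, such that the canonical and standard metrics on $L$ at $v$ differ by a factor at most $e^{b_v}$.
\end{lemma}

\begin{proof}
This is well known. There are finitely many polarization types. Cover their moduli spaces with level-$4$ structure by finitely many affine open sets $U$ over which the direct image of the universal bundle is free. Over $U$, duplication is given by quartic forms $\mathbf f$ with coefficients in $\mathcal O(U)$ and without common zero on the universal family. By the Nullstellensatz, on the fiber over $s\in U(\Qbar)$ the function $\bigl|\log(|\mathbf f(x)|_v/|x|_v^4)\bigr|$ is bounded by numbers whose sum over $v$ is $\ll 1+h(s)$. Now use Tate's telescoping series and Faltings' comparison $h(s)\ll h_A$ \cite{Fa83}.
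\end{proof}

Let $\bar L$ be $L$ with its canonical metrics. For a subvariety $Y$ of dimension $j$ put
\[
\hh(Y)=\frac{\bar L^{j+1}\cdot Y}{(j+1)\deg Y},\qquad h(Y)=\frac{\mathrm m(\Ch_Y)}{(j+1)\deg Y}.
\]
Here $\Ch_Y$ is the Chow form, and $\mathrm m$ is the sum over $v$ of the logarithmic Gauss norms ($v$ finite) and Mahler measures ($v$ infinite). We have $\hh(Y)\ge0$ and $\hh([q]Y)=q^2\hh(Y)$. Lemma~\ref{LemEmbed} and the comparison of Chow forms with arithmetic intersection numbers \cite[\S4.3]{BGS} give, uniformly in $Y$,
\begin{equation}\label{EqCompare}
|h(Y)-\hh(Y)|\ll h_A.
\end{equation}
Let $G$ be a form of degree $e\geq1$ that does not vanish on $Y$. By the geometric and arithmetic B\'ezout theorems \cite{BGS}, every component $Y'$ of $Y\cap\{G=0\}$ satisfies
\begin{equation}\label{EqBezout}
\deg Y'\le e\deg Y,\qquad \hh(Y')\ll \deg Y\,\bigl(e\,\hh(Y)+e\,h_A+h(G)\bigr).
\end{equation}

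\subsection{Heights of translates}
Give $\cV=A(\Qbar)\otimes\RR$ the norm $|u|=\hh_L(u)^{1/2}$. We use the same letter for a point and its image in $\cV$. Give $\Lie A_{\mathbb C}$ the Hermitian metric defined by $L$. Then $\NS(A)_\RR$ is identified with the space of self-adjoint elements of $\End(A)_\RR$, with $L$ corresponding to $1$ and nef classes to semipositive elements. The quadratic N\'eron--Tate height of a class $\nu$ is $\langle\nu u,u\rangle$, and $\tr\nu$ denotes the trace on $\Lie A_{\mathbb C}$.

For a smooth point $y\in Y(\mathbb C)$, let $p_y$ be the orthogonal projection of $\Lie A_{\mathbb C}$ onto $(T_yY)^\perp$. Put
\[
\nu_Y=\frac1{\deg Y}\int_{Y(\mathbb C)}p_y\;c_1(L)^j,
\]
where $c_1(L)$ is the invariant form. Clearly $0\le\nu_Y\le1$ and $\tr\nu_Y=g-j$.

\begin{lemma}\label{LemQuadratic}
The element $(j+1)\deg(Y)\,\nu_Y$ lies in $\NS(A)$. The function $f_Y(u)=\hh(Y-u)$ on $A(\Qbar)$ is the sum of $\langle\nu_Yu,u\rangle$, a linear form and a constant. If $Y$ has finite stabilizer, then every eigenvalue of $\nu_Y$ is $\gg(\deg Y)^{-g}$.
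\end{lemma}

\begin{proof}
Let $s\colon Y\times A\to A$ be the difference map. The morphism $u\mapsto[\Ch_{Y-u}]$ pulls $\mathcal O(1)$ back to a line bundle on $A$ whose class is the integral of $s^*c_1(L)^{j+1}$ along $Y$. Adjoining a vector $\xi$ to a basis of $T_yY$ multiplies the Gram determinant by $|p_y\xi|^2$. Hence this class is $(j+1)\deg(Y)\,\nu_Y$. By \eqref{EqCompare}, $f_Y$ has the stated form up to a bounded function.

By the theorem of the cube, the translate of $\bar L$ by $u$ is the sum of $\bar L$, a metrized bundle that is additive in $u$, and the constant $\hh_L(u)$. So $f_Y(nu)$ is a polynomial in $n\in\mathbb Z$ for each $u$, and the bounded function is constant.

A vector in the kernel of $\nu_Y$ is tangent to $Y$ at all smooth points, so it is tangent to the stabilizer. If the stabilizer is finite, our integral class is therefore ample, and $((j+1)\deg Y)^g\,l\det\nu_Y\ge1$. As all eigenvalues are at most $1$, each is at least $\det\nu_Y$.
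\end{proof}

Thus $f_Y$ extends to a non-negative quadratic function on $\cV$. On any finite-dimensional affine subspace it attains its minimum at some point $c$, and there
\begin{equation}\label{EqCentre}
f_Y(u)=\langle\nu_Y(u-c),u-c\rangle+f_Y(c).
\end{equation}
In particular $\sqrt{f_Y}$ is $1$-Lipschitz.

Let $e_Y(u)$ be the infimum of the numbers $a$ such that $\{x\in Y(\Qbar):|x-u|^2\le a\}$ is Zariski dense in $Y$. Zhang's theorem on successive minima \cite[Thm.~1.10]{Zh} gives
\begin{equation}\label{EqZhang}
e_Y(u)+j\inf_{x\in Y(\Qbar)}|x-u|^2\le(j+1)f_Y(u)
\end{equation}
for $u\in A(\Qbar)$, and hence for $u\in\cV$ by continuity. The gap principle \cite[Thm.~1.2]{GGK} implies that $e_X(0)\gg_d h_A$ if $X$ generates $A$, has positive dimension and degree at most $d$, and $X^\circ\neq\emptyset$. For such $X$ we get
\begin{equation}\label{EqGap}
\hh(X)\gg_d h_A.
\end{equation}

\section{A uniform form of Zhang's inequality}\label{SecZhang}

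The other half of Zhang's theorem says that $f_Y(u)\le e_Y(u)$. For effective results of this type see David--Philippon \cite{DP}. We need a uniform version with a constant arbitrarily close to $1$.

\begin{prop}\label{PropCover}
For $d\ge1$ and $0<\eta\le1$ there is $D=D(g,l,d,\eta)$ with the following property. Let $X\subseteq A$ have degree at most $d$, let $u\in\cV$, and let $a\ge\eta h_A$. Then $\{x\in X(\Qbar):|x-u|^2\le a\}$ is covered by at most $D$ subvarieties $Z\subseteq X$ with $\deg Z\le D$ and $f_Z(u)\le(1+\eta)a$.
\end{prop}

Let $Y\subsetneq\PP^N$ have dimension $j\ge1$ and degree $\delta$. Write $\Ch_Y$ as a form of degree $\delta$ in the exterior product of its $j+1$ arguments. For linear forms $\lambda=(\lambda_0,\dots,\lambda_{j+1})$ put
\begin{equation}\label{EqG}
G_Y(\lambda,y)=\Ch_Y\Bigl(\sum_{i=0}^{j+1}(-1)^iy_i\,\lambda_0\wedge\dots\wedge\widehat{\lambda_i}\wedge\dots\wedge\lambda_{j+1}\Bigr).
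\end{equation}
If the $\lambda_i$ have no common zero on $Y$, this is an equation of the cycle $\lambda_*Y$ in $\PP^{j+1}$. The excluded $\lambda$ form a set of codimension $2$. For generic $\lambda$ the cycle $\lambda_*Y$ is reduced.

\begin{lemma}\label{LemProj}
For $\eta>0$ there is $n=n(j,\delta,\eta)$ with the following property. Let $\Sigma\subseteq Y(\Qbar)$ consist of points with $h(x)\le a$. If every form of degree $n$ vanishing on $\Sigma$ vanishes on $Y$, then $h(Y)\le(1+\eta)(a+\log(N+1)+1)$.
\end{lemma}

\begin{proof}
Let $\lambda$ have indeterminate coefficients. Let $s$ and $b$ be the numbers of monomials in $y$ of degrees $n$ and $n-\delta$, and put $k=s-b$. Let $W$ be the $s\times b$ matrix of multiplication by $G=G_Y$. By hypothesis, a form of degree $n$ over $\Qbar(\lambda)$ that vanishes on $\lambda(\Sigma)$ is divisible by $G$. So there are $x_1,\dots,x_k\in\Sigma$ such that the $k\times s$ matrix $E$ of evaluation at the $\lambda(x_i)$ has kernel equal to the image of $W$.

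The maximal minors of $E$ are then, up to sign, $R$ times the complementary minors of $W$, for some $R\in\Qbar(\lambda)^\times$. The minors of $W$ have no common factor, because $W$ is injective for $\lambda$ outside a set of codimension $2$. Hence $R$ is a polynomial, and $\mathrm m(R)\ge0$.

At a finite place, Gauss' lemma gives $|R|_v|G|_v^b\le\prod_i|x_i|_v^n$. At an infinite place, fix $\lambda$ with coefficients of modulus $1$. Hadamard's inequality gives
\[
\|{\textstyle\bigwedge^k}E\|_2\le s^{k/2}(N+1)^{nk}\prod_i|x_i|_v^n .
\]
Let $q_1,\dots,q_b$ be an orthonormal eigenbasis of $W^*W$, viewed as forms in $y$. On the unit torus $\sum_i|q_i|^2=b$. Integrating over this torus, Jensen's inequality yields
\[
\log\|{\textstyle\bigwedge^b}W\|_2^2=\sum_i\log\int|G|^2|q_i|^2\ge\sum_i\int|q_i|^2\log|G|^2=b\int\log|G|^2 .
\]
Now integrate over $\lambda$ and sum over $v$. We obtain
\[
b\,\mathrm m(G)\le k\bigl(na+n\log(N+1)+\tfrac12\log s\bigr).
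\]
The leading coefficient of $G$ in $y_0$ is $\Ch_Y$, so $\mathrm m(G)\ge\mathrm m(\Ch_Y)$. The lemma follows because $kn/b\to(j+1)\delta$ and $(\log s)/n\to0$ as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropCover}]
We use induction on $\dim X$, the case of a point being clear. If $f_X(u)\le(1+\eta)a$, take $Z=X$. Otherwise it suffices to put our set $\Sigma$ into a proper closed subset of bounded degree.

Choose $u'\in A(\Qbar)$ so close to $u$ that $f_X(u')>(1+\eta)a$ and $|x-u'|^2\le(1+\eta/4)a$ on $\Sigma$. Put $Y=[q](X-u')$. By \eqref{EqCompare} we have $h(Y)\ge q^2(1+\eta)a-O(h_A)$, whereas the points of $[q](\Sigma-u')$ have height at most $q^2(1+\eta/4)a+O(h_A)$. As $a\ge\eta h_A$, the conclusion of Lemma~\ref{LemProj} with $\eta/4$ fails for some $q=q(g,l,\eta)$. Since $\deg Y\le q^{2g}d$, a form of bounded degree vanishes on $[q](\Sigma-u')$ but not on $Y$. Its pull-back cuts out the required subset of $X$.
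\end{proof}

\section{A Vojta inequality without cones}\label{SecVojta}

\begin{prop}\label{PropVojta}
For $D\ge2$ and $r\ge1$ there are integers $T\ge D$ and $n_0$, with
\[
\log T\ll r^2\log D,\qquad n_0\ll r^3\log D,
\]
such that the following holds. Let $j\ge1$ and $0<\xi\le1/T$. Let $Y_1,\dots,Y_{n_0}\subseteq A$ be subvarieties of dimension $j$ and degree at most $D$, with finite stabilizers. Let $P_i\in Y_i(\Qbar)$ be points that span a subspace of $\cV$ of dimension at most $r$ and satisfy
\[
\hh(Y_i)+h_A\le\xi\,\hh(P_i),\qquad \hh(P_{i+1})\ge T\,\hh(P_i).
\]
Then some $P_i$ lies on a subvariety $Y'\subseteq Y_i$ of dimension $j-1$ with $\deg Y'\le T$ and $\hh(Y')+h_A\le T\xi\,\hh(P_i)$.
\end{prop}

We use two known results. The first is Yuan's inequality \cite[Thm.~2.2]{Yu08}, \cite[Thm.~5.2.2]{YZ}. If $\bar{\mathcal A}$ and $\bar{\mathcal B}$ are nef adelic line bundles on a projective variety of dimension $n$, and $\bar{\mathcal A}^{n+1}>(n+1)\bar{\mathcal A}^n\bar{\mathcal B}$, then a positive multiple of $\bar{\mathcal A}-\bar{\mathcal B}$ has a non-zero section of norm at most $1$ at all places.

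The second is Faltings' product theorem, in the following weakened form of Evertse's explicit version \cite[Corollary to Thms.~1 and 2]{Ev}. Let $k\ge2$, $n=kj$, $0<\beta\le1$ and $T_1=(2n/\beta)^{Cn}$, where $C$ is a suitable absolute constant. Let $\Theta\ne0$ be a multihomogeneous form on $(\PP^j)^k$ whose degrees satisfy $d_i/d_{i+1}\ge T_1$. Suppose that $\Theta$ has index greater than $\beta$ at a point, a derivative in the $i$-th factor having weight $1/d_i$. Then this point lies in a product of subvarieties $Z_1\times\dots\times Z_k\neq(\PP^j)^k$ with
\begin{equation}\label{EqProduct}
\deg Z_i\le T_1,\qquad d_i\,h_{\mathrm{FS}}(Z_i)\le T_1\bigl(d_1+\dots+d_k+h(\Theta)\bigr).
\end{equation}
Here $h_{\mathrm{FS}}$ is the unnormalized Fubini--Study height.

\begin{proof}[Proof of Proposition~\ref{PropVojta}]
By Lemma~\ref{LemQuadratic} there is $\theta=\theta(g,l,D)\le1$ with $\nu_{Y_i}\ge\theta$ and $\log(1/\theta)\ll\log D$. Put $\sigma=\frac12(\theta/(2e)^g)^{gr}$. Choose a rational $\epsilon$ between $\sigma/(4g^2r)$ and $\sigma/(2g^2r)$, and put
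\[
\eta=\epsilon/4,\qquad n_0=gr\lceil r\log(4/\eta)\rceil .
\]
Then $\log(1/\epsilon)\ll r\log D$. We take $T=\lceil D^{C'r^2}\rceil$ with $C'=C'(g,l)$ large.

Let $H=\hh(P_{n_0})$, $a_i=\lceil(H/\hh(P_i))^{1/2}\rceil$ and $u_i=a_iP_i/\sqrt H$. Then
\begin{equation}\label{EqWeights}
1\le|u_i|\le2,\qquad a_i^2(\hh(Y_i)+h_A)\le4\xi H .
\end{equation}

\medskip\noindent\textbf{Step 1: Selection of the points.}
For a set $B$ of indices let $w(B)=\det(\langle u_i,u_{i'}\rangle/\eta)_{i,i'\in B}$, with $w(\emptyset)=1$. Choose a set that maximizes $w$, remove its indices, and repeat with the remaining ones. Each chosen set is non-empty, has at most $r$ elements, and satisfies $1\le w\le(4/\eta)^r$. The successive values of $w$ do not increase. By the choice of $n_0$, there are $g$ consecutive sets $B_1,\dots,B_g$ with $w(B_g)\ge w(B_1)/e$.

Discard all other indices and renumber the remaining ones as $1,\dots,k$, keeping their order. Then $2\le g\le k\le gr$. The Gram matrix $S$ of $u_1,\dots,u_k$ satisfies
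\begin{equation}\label{EqGram}
\det(1+S/\eta)=\sum_{B\subseteq\{1,\dots,k\}}w(B)\le2^kw(B_1).
\end{equation}
Put $Y=\prod Y_i$, $P=(P_1,\dots,P_k)$ and $n=\dim Y=kj\le g^2r$.

\medskip\noindent\textbf{Step 2: The line bundle.}
For a real symmetric $k\times k$ matrix $Q$, let $\cM_Q$ be the class on $A^k$ attached to the quadratic form $\sum Q_{ii'}\langle a_ix_i,a_{i'}x_{i'}\rangle$. Put $\cN=\cM_1$. Intersection numbers are taken on $Y$.

Take first $Q=(1+S/\eta)^{-1}$, so that $0<Q\le1$ and $\tr(QS)\le\eta k$. Let $y_i\in Y_i(\mathbb C)$ be independent random points with laws $c_1(L)^j/\deg Y_i$. The ratio $\cM_Q^n/\cN^n$ is the expected determinant of the Hermitian form $Q\otimes1$ on $\bigoplus T_{y_i}Y_i$. By Jacobi's identity for complementary minors, this determinant is $(\det Q)^g$ times the determinant of $Q^{-1}\otimes1$ on the orthogonal complement. Using $\det(1+UU^*)=\det(1+U^*U)$, we find
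\[
\frac{\cM_Q^n}{\cN^n}=(\det Q)^g\;\EE\det\Bigl(1+\eta^{-1}\sum_iu_iu_i^{t}\otimes p_{y_i}\Bigr).
\]

For Hermitian matrices $U>0$ and $U'\ge0$ we have $\det(U+U')\ge(1+\tr U^{-1}U')\det U$, with equality if $U'$ has rank one. Let $e_1,\dots,e_g$ be an orthonormal basis of $\Lie A_{\mathbb C}$. We have $\EE p_{y_i}=\nu_{Y_i}\ge\theta e_\alpha e_\alpha^*$. So the expectation does not increase when we replace $p_{y_i}$ by $\theta e_\alpha e_\alpha^*$ for $i\in B_\alpha$, one index at a time. It is therefore at least
\[
\prod_{\alpha=1}^g\det\Bigl(1+\theta\eta^{-1}\sum_{i\in B_\alpha}u_iu_i^t\Bigr)\ge\theta^k\prod_\alpha w(B_\alpha)\ge\theta^ke^{-g}w(B_1)^g .
\]
With \eqref{EqGram} this gives $\cM_Q^n\ge2\sigma\cN^n$.

Now replace $Q$ by a nearby rational matrix such that, with $\cM=\cM_Q$,
\[
0<Q<1,\qquad\tr(QS)\le2\eta k,\qquad\cM^n\ge\sigma\cN^n .
\]
Both $Q$ and $1-Q$ are positive rational combinations of matrices $zz^t$ with $z\in\mathbb Z^k\setminus\{0\}$. So $\cM$ and $\cM'=\cN-\cM$ are symmetric $\QQ$-line bundles whose canonical metrics are nef. More precisely,
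\begin{equation}\label{EqMprime}
\bar\cM'=\sum_\alpha c_\alpha\,\psi_\alpha^*\bar L,\qquad c_\alpha>0,\qquad\sum_\alpha c_\alpha\le\tr(1-Q)\le k,
\end{equation}
for some homomorphisms $\psi_\alpha\colon A^k\to A$. Finally,
\begin{equation}\label{EqNegative}
h_{\bar\cM-\epsilon\bar\cN}(P)=H\bigl(\tr(QS)-\epsilon\tr S\bigr)\le-\epsilon kH/2 .
\end{equation}

\medskip\noindent\textbf{Step 3: A small section.}
By \eqref{EqWeights},
\[
\bar\cN^{n+1}=(n+1)\cN^n\sum a_i^2\hh(Y_i)\le4(n+1)k\xi H\cN^n .
\]
Let $\bar{\mathcal A}$ be $\bar\cM$ with its archimedean metrics rescaled so that heights increase by $\tau=9k\xi H$. Since $\bar\cM$ and $\bar\cM'$ are nef,
\[
\bar{\mathcal A}^{n+1}\ge(n+1)\tau\sigma\cN^n,\qquad \bar{\mathcal A}^n\bar\cN\le\bar\cN^{n+1}+n\tau\cN^n .
\]
As $\epsilon n\le\sigma/2$, Yuan's inequality applies with $\bar{\mathcal B}=\epsilon\bar\cN$. For some $q\ge1$, which we may take as divisible as we like, we get a non-zero section $s$ of $q(\cM-\epsilon\cN)$ on $Y$ with
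\begin{equation}\label{EqSmall}
\sum_v\log\|s\|_{v,\sup}\le9qk\xi H .
\end{equation}

\medskip\noindent\textbf{Step 4: Local coordinates.}
For each $i$ choose linear forms $\lambda_{i,0},\dots,\lambda_{i,j+1}$ with three properties: $\lambda_{i,0}(P_i)\ne0$; the first $j+1$ of them have no common zero on $Y_i$; and $G_i=G_{Y_i}(\lambda_i,\cdot)$ has non-zero discriminant in $y_{j+1}$. This amounts to avoiding a hypersurface of degree $O(D^2)$, so we can take integer coefficients of size $O(D^2)$.

Then $\pi_i=(\lambda_{i,0}:\dots:\lambda_{i,j})$ is a finite map $Y_i\to\PP^j$ of degree $\deg Y_i$, and $\lambda_i$ is finite and birational from $Y_i$ onto $\{G_i=0\}$. Moreover $h(G_i)\ll D^2(\hh(Y_i)+h_A)$. Taking a coordinate of $\PP^N$ as the last form in \eqref{EqG} gives an integral equation for that coordinate over $\lambda_{i,0},\dots,\lambda_{i,j}$, with the same height bound. Hence the canonical metric on $L|_{Y_i}$ differs from the standard metric of $\pi_i^*\mathcal O(1)$ by a factor at most $e^{c_{i,v}}$, where $\sum_vc_{i,v}\ll D^2(\hh(Y_i)+h_A)$. By \eqref{EqWeights},
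\begin{equation}\label{EqErrors}
k\sum_vb_v+\sum_ia_i^2\Bigl(1+\sum_vc_{i,v}\Bigr)\ll kD^2\xi H .
\end{equation}

If $\partial G_i/\partial y_{j+1}$ vanishes at $\lambda_i(P_i)$ for some $i$, then \eqref{EqBezout} provides $Y'$ and we are done. Assume that it does not. Then $\pi_i$ is \'etale at $P_i$, and we use the $\lambda_{i,\alpha}/\lambda_{i,0}$ with $1\le\alpha\le j$ as local coordinates.

Expand $G_i(1,\cdot)$ at $\lambda_i(P_i)$ and divide by the linear coefficient in the last variable. Let $C_{i,v}\ge1$ be the largest absolute value of a coefficient. Then $\sum_v\log C_{i,v}\ll D^2\hh(P_i)$. By the contraction principle, the last variable is an analytic function of the others on an open polydisc of radius $\rho_{i,v}\le1$, along which $\partial G_i/\partial y_{j+1}\neq0$. We can take $\rho_{i,v}=C_{i,v}^{-2}$ at finite places and $\rho_{i,v}\gg C_{i,v}^{-2}$ at infinite ones. As $\lambda_i$ is an isomorphism over the smooth locus of $\{G_i=0\}$, the map $\pi_i$ has an analytic section through $P_i$ on this polydisc, and
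\begin{equation}\label{EqRadii}
\sum_v\log(1/\rho_{i,v})\ll D^2\hh(P_i)\ll D^2H/a_i^2 .
\end{equation}

\medskip\noindent\textbf{Step 5: The index.}
Among the multi-indices $J=(J_1,\dots,J_k)$ with non-zero Taylor coefficient $\partial_Js(P)$, choose one that minimizes $\iota=\sum|J_i|/(qa_i^2)$. By minimality, $\partial_Js(P)$ is a well-defined element of the fiber of $q(\cM-\epsilon\cN)$ at $P$.

Fix $v$. For each $\alpha$ in \eqref{EqMprime}, take a coordinate of $\PP^N$ of largest absolute value at $\psi_\alpha(P)$. The product of the pull-backs of these coordinates, with exponents $qc_\alpha$, is a section $t_v$ of $q\cM'$. It satisfies $\|t_v\|_{v,\sup}\le e^{qkb_v}$ and $\|t_v(P)\|_v\ge e^{-qkb_v}$.

Put $\delta_i=q(1-\epsilon)a_i^2$ and $s_0=\prod\lambda_{i,0}^{\delta_i}$. Then $st_v/s_0$ is an analytic function on the product of the polydiscs. Its $J$-th coefficient is $\partial_Js(P)\,t_v(P)/s_0(P)$. On this product, $\log\|s_0\|_v$ differs from its value at $P$ by at most $\sum\delta_i(2c_{i,v}+\log^+|2|_v)$. Cauchy's inequality gives
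\[
\log\|\partial_Js(P)\|_v\le\log\|s\|_{v,\sup}+2qkb_v+\sum_i\delta_i(2c_{i,v}+\log^+|2|_v)+\sum_i|J_i|\log\frac1{\rho_{i,v}} .
\]
Sum over $v$. The left side is at least $q\epsilon kH/2$ by \eqref{EqNegative}. The right side is $\ll qD^2H(k\xi+\iota)$ by \eqref{EqSmall}--\eqref{EqRadii}. Since $\xi\le1/T$, we conclude that $\iota\gg\epsilon/D^2$.

\medskip\noindent\textbf{Step 6: The product theorem.}
Let $t$ be any one of the sections $t_v$. Let $\Theta$ be the norm of $st$ under the map $\pi=\prod\pi_i$, whose degree is $\Delta\le D^k$. It is a non-zero form on $(\PP^j)^k$ of degrees $d_i=\Delta\delta_i$, and $d_i/d_{i+1}\ge T/4$. Its coefficients are bounded by its supremum on the unit polydisc. So \eqref{EqSmall} and \eqref{EqErrors} give
\[
d_1+\dots+d_k+h(\Theta)\ll\Delta qkD^2\xi H .
\]

The quotient $\pi^*\Theta/(st)$ is integral over the local ring of $Y$ at the smooth point $P$, hence regular there. Thus $\Theta$ has index at least $\iota/\Delta$ at $\pi(P)$. The product theorem applies with $\log(1/\beta)\ll r\log D$, so that $\log T_1\ll r^2\log D$.

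By \eqref{EqProduct}, some $\pi_i(P_i)$ lies on a subvariety $Z_i\subsetneq\PP^j$ with $\deg Z_i\le T_1$ and $h_{\mathrm{FS}}(Z_i)\ll T_1kD^2\xi\hh(P_i)$. Specializing the Chow form of $Z_i$, we get a non-zero form that vanishes on $Z_i$, of degree at most $T_1$ and height $\ll h_{\mathrm{FS}}(Z_i)+T_1\log T_1$. Pull it back by $\pi_i$ and apply \eqref{EqBezout} to a component $Y'$ through $P_i$. Since $1\le\hh(Y_i)+h_A\le\xi\hh(P_i)$, the required bounds hold if $C'$ is large enough.
\end{proof}

\section{Proof of the bound on dyadic intervals (Theorem \ref{ThmScales})}\label{SecScales}

We prove the same bound for the numbers $|P-u|^2$, where $u\in\cV$ is arbitrary, by induction on $m$. We may assume that $m,r\ge1$ and that the finite set $X^\circ(\Qbar)\cap\Gamma$ is non-empty.

Translate by a point of this set. Then replace $A$ by the abelian subvariety generated by $X$, the group $\Gamma$ by its intersection with that subvariety, and $u$ by its orthogonal projection to the new $\Gamma\otimes\RR$. This lowers all $|P-u|^2$ by the same non-negative constant, which is harmless. Now $l$ is bounded in terms of $g$ and $d$. Next move $u$ slightly into $\Gamma\otimes\QQ$, changing each non-zero value by a factor at most $2$. Replacing $\Gamma$ by its division group and translating again, we may assume $u=0$.

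By \eqref{EqGap}, we can apply Proposition~\ref{PropCover} with $a=\hh(X)/3$. So the points of height at most $\hh(X)/3$ lie on boundedly many proper subvarieties $Z$ of bounded degree. As $X^\circ\cap Z\subseteq Z^\circ$, the induction hypothesis deals with them.

For the other points, let $T(\cdot)$ and $n_0(\cdot)$ be the functions of $D$ in Proposition~\ref{PropVojta}. Define
\[
D_m=\max\{2,d\},\qquad D_{j-1}=T(D_j),\qquad\xi_0=1/2,\qquad\xi_j=\xi_{j-1}/D_{j-1}.
\]
Then $\log D_j\ll_dr^{2(m-j)}$. Call $P\in X^\circ(\Qbar)\cap\Gamma$ \emph{$j$-large} if it lies on a subvariety $Y\subseteq X$ of dimension $j$ with $\deg Y\le D_j$ and $\hh(Y)+h_A\le\xi_j\hh(P)$. Such a $Y$ has finite stabilizer because $P\in X^\circ$. No point is $0$-large.

A point that is not $m$-large has height less than $(\hh(X)+h_A)/\xi_m$. By \eqref{EqGap}, the range from $\hh(X)/3$ to this number is covered by $O_d(r^{2m})$ dyadic intervals.

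Every remaining point is $j$-large but not $(j-1)$-large for some $1\le j\le m$. For fixed $j$, Proposition~\ref{PropVojta} shows that there is no sequence of $n_0(D_j)$ such points whose heights increase by factors of at least $T(D_j)$. So their heights lie in $n_0(D_j)$ intervals $[H,T(D_j)H]$. These are covered by $O(r^5(\log D_j)^2)=O_d(r^{4m+1})$ dyadic intervals. \qed

\section{Recovering subvarieties from noisy points}\label{SecNoise}

In this section $X\subseteq A$ has degree at most $d$ and dimension $m<\kappa\le g$. Put $\theta_j=1-j/\kappa$, so that $\theta_j\geq1/g$ for $j\le m$. Let $V_0$ be a subspace of $A_\kappa(\Qbar)\otimes\RR$ of dimension $r_0\ge1$. Let $\zeta_0$ be the centered Gaussian vector in $V_0$ whose covariance is $1/r_0$ times the identity.

\subsection{The noise}

\begin{lemma}\label{LemNoise}
\begin{enumerate}
\item[(i)] If $\dim Y=j$, then $\langle\nu_Yu,u\rangle\ge\theta_j|u|^2$ for $u\in V_0$.
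\item[(ii)] There is a centered Gaussian vector $\zeta_1$ in a finite-dimensional subspace of $\cV$, independent of $\zeta_0$, such that $\zeta=\zeta_0+\zeta_1$ has covariance at most $(1+g^2)/r_0$ and satisfies $\EE\langle\nu\zeta,\zeta\rangle=\tr\nu/\kappa$ for all $\nu\in\NS(A)_\RR$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subvariety $A_\kappa$ is stable under $\End(A)$. Let $\nu$ be nef, and consider the spectral projector for the largest eigenvalue of $\nu$ on $\Lie A_{\kappa,\mathbb C}$. It is a polynomial in $\nu$, hence a non-zero nef class on $A_\kappa$. Its restriction to some simple $B$ with $\nd(B)\ge\kappa$ is non-zero, so its rank is at least $\kappa$. The eigenvalue is therefore at most $\tr\nu/\kappa$, and
\begin{equation}\label{EqEigen}
\langle\nu u,u\rangle\le(\tr\nu/\kappa)\,|u|^2\qquad(u\in V_0).
\end{equation}
Taking $\nu=1-\nu_Y$ proves (i).

For each isotypic component $A^{(i)}$ of $A$, choose a finite-dimensional subspace $U_i\subseteq A^{(i)}(\Qbar)\otimes\QQ$ that is stable under $\End(A)$ and has dimension at least $r_0$. This is possible because $A^{(i)}(\Qbar)$ has infinite rank. The algebra $\End(A^{(i)})_\QQ$ is simple, so its characters on $U_i$ and on $H_1(A^{(i)}(\mathbb C),\QQ)$ are proportional. Let $\zeta'$ be the sum of independent Gaussian vectors in the $U_i\otimes\RR$ with scalar covariances $\dim A^{(i)}/\dim U_i$. Then $\EE\langle\nu\zeta',\zeta'\rangle=\tr\nu$ for all $\nu$.

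Write the linear form $\nu\mapsto\tr\nu/\kappa-\EE\langle\nu\zeta_0,\zeta_0\rangle$ as $\tr(\nu\beta)$ with $\beta\in\NS(A)_\RR$. By \eqref{EqEigen} it is non-negative on nef classes. Testing it on the spectral projectors of $\beta$ shows that $\beta\ge0$, and testing it on $1$ shows that $\beta\le g$. Take $\zeta_1=\beta^{1/2}\zeta'$.
\end{proof}

\subsection{Lists of subvarieties}
For $P\in\cV$ and $t>0$ put
\[
\Phi_Y(P,t)=\theta_{\dim Y}+tf_Y(P),\qquad\Phi(P,t)=\inf_{Y\subseteq X}\Phi_Y(P,t)\ge\theta_m .
\]

\begin{prop}\label{PropList}
For $\epsilon>0$ and $B\ge1$ there are $D$ and $r_*$, depending only on $g,l,d,\epsilon,B$, with the following property. Suppose that $r_0\ge r_*$ and $0<t\le B/h_A$. Then one can attach to each $u\in\cV$ a list $\cL_t(u)$ of at most $D$ subvarieties of $X$, so that for every $P\in\cV$ with $\Phi(P,t)\le2$ some $Y\subseteq X$ satisfies
\[
\Phi_Y(P,t)\le\Phi(P,t)+\epsilon,\qquad\operatorname{Prob}\bigl(Y\in\cL_t(P+\zeta/\sqrt t)\bigr)\ge1-\epsilon .
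\]
\end{prop}

\begin{proof}
Put $s=t^{-1/2}$ and $\varphi_Y=(f_Y+s^2)^{1/2}$. Let $\varphi_j$ be the infimum of $\varphi_Y$ over all $Y\subseteq X$ of dimension at least $j$, of any degree. Put $\varphi=\varphi_0$ and $\varphi_{m+1}=\infty$. For $j\le m$ these functions are $1$-Lipschitz and at least $s$.

\medskip\noindent\textbf{Step 1: Near-minimizers of largest dimension.}
Let $0<\sigma\le1$ and suppose that $\varphi_{j+1}(u)>(1+5g\sigma)\varphi(u)$. We claim that the number of $Y\subseteq X$ of dimension $j$ with $\varphi_Y(u)\le(1+\sigma)\varphi(u)$ is bounded in terms of $g,l,d,\sigma,B$.

Put $a_0=\varphi(u)^2-s^2$ and $a=a_0+4g\sigma\varphi(u)^2$. Every $x\in X(\Qbar)$ satisfies $|x-u|^2\ge a_0$, whereas $f_Y(u)\le a_0+3\sigma\varphi(u)^2$. So \eqref{EqZhang} gives $e_Y(u)<a$. Hence $Y$ is contained in one of the varieties $Z$ that Proposition~\ref{PropCover} provides for $u$, $a$ and $\eta=\sigma/B$. These satisfy
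\[
\varphi_Z(u)^2\le(1+\sigma)a+s^2\le(1+9g\sigma)\varphi(u)^2<\varphi_{j+1}(u)^2 .
\]
Thus $\dim Z\le j$ and $Y=Z$, which proves the claim.

\medskip\noindent\textbf{Step 2: The lists.}
Let $0<\epsilon'\le1$ be small and put $\sigma_j=\epsilon'(40g)^{j-m-1}$. For $Y\subseteq X$ of dimension $j$ let
\[
U_Y=\{u:\ \varphi_Y(u)<(1+\sigma_j)\varphi(u),\quad\varphi_{j+1}(u)\ge(1+\sigma_{j+1})\varphi(u)\}.
\]
These countably many sets cover $\cV$, as one sees by taking the largest $j$ with $\varphi_j(u)<(1+\sigma_j)\varphi(u)$. Let $\cL_t(u)$ consist of the $Y$ with $\operatorname{dist}(u,U_Y)\le2\sigma_0s$. For such $Y$, the Lipschitz property gives
\[
\frac{\varphi_Y(u)}{\varphi(u)}\le\frac{1+3\sigma_j}{1-2\sigma_j}\le1+6\sigma_j,\qquad
\frac{\varphi_{j+1}(u)}{\varphi(u)}\ge\frac{1+(40g-2)\sigma_j}{1+2\sigma_j}>1+30g\sigma_j .
\]
By Step 1 the lists have length at most some $D$. Their members satisfy $\varphi_Y(u)\le(1+\epsilon')\varphi(u)$.

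\medskip\noindent\textbf{Step 3: A member that does not depend on the noise.}
Let $\mu$ be the law of $P+s\zeta$. Write $U^+$ for the closed $\sigma_0s$-neighborhood of a set $U$, and put $z=\sigma_0(r_0/(1+g^2))^{1/2}$. The Gaussian isoperimetric inequality \cite{Bo} says that $\mu(U^+)\ge\mathsf N(\mathsf N^{-1}(\mu(U))+z)$, where $\mathsf N$ is the standard normal distribution function. In particular,
\[
\mu(U^+)\ge\min\{e^{z^2/2}\mu(U),\,1/2\}.
\]
We have $\sum_Y\mu(U_Y)\ge1$ and $\sum_Y\mu(U_Y^+)\le D$. If $r_0$ is so large that $e^{z^2/2}>D$, some $Y$ must have $\mu(U_Y^+)\ge1/2$. Applying the inequality once more, we find that $Y\in\cL_t(P+s\zeta)$ with probability at least $\mathsf N(z)$. This tends to $1$ as $r_0\to\infty$.

On this event, $\varphi_Y\le(1+\epsilon')\varphi_{Y'}$ at $P+s\zeta$ for every $Y'\subseteq X$. By Lemma~\ref{LemNoise}(ii),
\[
t\,\EE\,\varphi_{Y'}(P+s\zeta)^2=tf_{Y'}(P)+\frac{g-\dim Y'}\kappa+1=\Phi_{Y'}(P,t)+\frac g\kappa .
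\]
The variable $\sqrt t\,\varphi_{Y'}(P+s\zeta)$ is a $1$-Lipschitz function of $\zeta$, so its variance is at most $(1+g^2)/r_0$. By Chebyshev's inequality,
\[
(\Phi_Y(P,t)+g/\kappa)^{1/2}\le(1+\epsilon')(\Phi_{Y'}(P,t)+g/\kappa)^{1/2}+O(r_0^{-1/2}).
\]
Take the infimum over $Y'$. Since $\Phi(P,t)\le2$, the proposition follows on choosing first $\epsilon'$ small and then $r_*$ large.
\end{proof}

\section{Proof of the main theorem (Theorem \ref{ThmMain})}\label{SecMain}

We write $\mathsf H$ for entropy and $\mathsf I$ for mutual information. Besides the chain rule we use two standard facts \cite{CT}. First, suppose that a random variable $Y$ takes at most $M$ values and lies, with probability at least $1-\epsilon$, in a list of length $D$ computed from $w$ and from independent randomness. Then Fano's inequality gives
\begin{equation}\label{EqFano}
\mathsf H(Y\mid w)\le\log(2D)+\epsilon\log M .
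\end{equation}
Second, if $x$ is a random vector in $V_0$ independent of $\zeta_0$, then the capacity bound for the Gaussian channel gives
\begin{equation}\label{EqChannel}
\mathsf I(x;\,x+\zeta_0/\sqrt t)\le\tfrac12r_0t\,\EE|x|^2 .
\end{equation}

\subsection{Proof of Theorem 1.1$'$ over $\Qbar$}
Let $\Sigma=X^\circ(\Qbar)\cap\Gamma$, which we assume non-empty. We show by induction on $m$ that, for every $0<\gamma\le1/4$,
\begin{equation}\label{EqGoal}
\log\#\Sigma\le\frac r2\log\frac1{\theta_m}+O(\gamma r)+O_\gamma(1+r_1).
\end{equation}
Here the first implied constant depends only on $g$ and $d$, and the second also on $\gamma$. As $\gamma$ is arbitrary, this is equivalent to Theorem~1.1$'$.

The case $m=0$ is trivial. For $m\ge1$, translate by a point of $\Sigma$ and pass to the abelian subvariety generated by $X$. This increases neither $r$ nor $r_1$. So we may assume that $X$ generates $A$, and then $l$ is bounded.

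Put $V=\Gamma\otimes\RR$ and $V_0=(\Gamma\cap A_\kappa)\otimes\RR$, so that $r_0=\dim V_0=r-r_1$. By \cite[Thm.~1.1$'$]{GGK},
\begin{equation}\label{EqGGK}
\log\#\Sigma=O(1+r).
\end{equation}
Hence we may assume that $r_0$ exceeds any given function of $g,d,\gamma$. In particular $A_\kappa\neq0$ and $\kappa\le g$. We will repeatedly replace $\Sigma$ by a subset, each time lowering $\log\#\Sigma$ by no more than the error terms in \eqref{EqGoal}.

\medskip\noindent\textbf{Step 1: Reduction to one scale.}
Translate so that $0\in\Sigma$ minimizes $f_X$ on $\Sigma$. For $P\in\Sigma$ we have $f_X(P)\ge\hh(X)\gg h_A$ by \eqref{EqGap}. Since $X$ has finite stabilizer, Lemma~\ref{LemQuadratic} and \eqref{EqCentre} also give $|P|^2\ll f_X(P)+f_X(0)\le2f_X(P)$.

By Theorem~\ref{ThmScales}, we may shrink $\Sigma$ so that all its heights lie in one interval $[H,2H]$. With $R^2=2H+h_A$ we then have
\[
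|P|\le R,\qquad f_X(P)\ge c_0R^2\qquad(P\in\Sigma),
\]
where $0<c_0\le1$ depends only on $g$ and $d$.

\medskip\noindent\textbf{Step 2: Clusters.}
Put $\rho_j^2=(\gamma/50g)^{m-j}c_0R^2$. For $P\in\Sigma$, take the largest $j$ for which there is a subvariety $Y(P)\subseteq X$ of dimension $j$ with
\[
P\in Y(P),\qquad f_{Y(P)}(P)\le\gamma\rho_j^2 .
\]
The value $j=0$ is admissible and $j=m$ is not. Shrink $\Sigma$ so that $j$ is constant, and write $\rho=\rho_j$.

Given $u\in V$, apply Proposition~\ref{PropCover} with $a=10g\rho^2\gg_\gamma h_A$. We get $O_\gamma(1)$ varieties $Z$ of degree $O_\gamma(1)$ with $f_Z(u)\le20g\rho^2$. We claim that
\begin{equation}\label{EqCluster}
\text{if $P\in\Sigma$ and $|P-u|\le2\rho$, then $Y(P)$ is one of these $Z$.}
\end{equation}
Indeed $f_{Y(P)}(u)\le9\rho^2$, so $e_{Y(P)}(u)<a$ by \eqref{EqZhang}, and $Y(P)$ lies in some $Z$. Then $P\in Z$ and $f_Z(P)\le49g\rho^2\le\gamma\rho_{j+1}^2$. The maximality of $j$ forces $\dim Z=j$, which proves the claim. In particular $\deg Y(P)=O_\gamma(1)$.

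The orthogonal complement of $V_0$ in $V$ has dimension $r_1$. Its ball of radius $R$ is covered by $e^{O_\gamma(r_1)}$ balls of radius $\sqrt\gamma\rho$. So we may shrink $\Sigma$ and find $p$ in this complement such that every $P\in\Sigma$ is within $\sqrt\gamma\rho$ of its orthogonal projection $\tilde P$ to $p+V_0$. Testing $\Phi$ with $Y(P)$, we get
\begin{equation}\label{EqFine}
\Phi(\tilde P,t)\le\theta_j+4\gamma\le2\qquad(t\le\rho^{-2}).
\end{equation}

\medskip\noindent\textbf{Step 3: The potential.}
Let $K$ be the least positive integer with $(1+\gamma)^{1-K}R^2\le\gamma\rho^2$, so that $K=O_\gamma(1)$. Put
\[
t_i=(1+\gamma)^{i-K}\rho^{-2}\quad(0\le i\le K),\qquad\epsilon=\gamma/K .
\]
Let $Y_i(P)$ be the variety that Proposition~\ref{PropList} attaches to $\tilde P$, $t_i$ and $\epsilon$. Shrink $\Sigma$ a last time, so that the numbers
\[
\vartheta_i=\theta_{\dim Y_i(P)},\qquad\beta_i=\epsilon\bigl\lceil t_if_{Y_i(P)}(\tilde P)/\epsilon\bigr\rceil
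\]
do not depend on $P$. There are only $O_\gamma(1)$ possibilities for them.

The sums $\Psi_i=\vartheta_i+\beta_i$ satisfy $1/g\le\theta_m\le\Psi_i\le\Phi(\tilde P,t_i)+2\epsilon$. Testing $\Phi(\tilde P,t_{i-1})$ with $Y_i(P)$ gives
\[
\Psi_{i-1}\le\vartheta_i+\frac{\beta_i}{1+\gamma}+2\epsilon=\Psi_i-\frac{\gamma\beta_i}{1+\gamma}+2\epsilon .
\]
Hence $\gamma\beta_i/\Psi_i\le(1+\gamma)\bigl(\log(\Psi_i/\Psi_{i-1})+2g\epsilon\bigr)$. Summing over $i$ and using \eqref{EqFine}, we obtain
\begin{equation}\label{EqTelescope}
\sum_{i=1}^K\frac{\gamma\beta_i}{\Psi_i}\le\log\frac{\theta_j}{\theta_m}+O(\gamma).
\end{equation}

\medskip\noindent\textbf{Step 4: The information in a noisy point.}
Let $P$ be uniformly distributed on $\Sigma$. Using independent copies of $\zeta_0$, define
\[
w_1=\tilde P+\frac{\zeta_0^{(0)}}{\sqrt{t_1}},\qquad z_i=\tilde P+\frac{\zeta_0^{(i)}}{\sqrt{\gamma t_i}},\qquad w_{i+1}=\frac{w_i+\gamma z_i}{1+\gamma}\qquad(1\le i<K).
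\]
Then $w_i-\tilde P$ is independent of $P$ and has the law of $\zeta_0/\sqrt{t_i}$. As $t_1R^2\le\gamma$, \eqref{EqChannel} gives $\mathsf I(P;w_1)\le\gamma r/2$.

Write $Y_i=Y_i(P)$. With probability at least $1-\epsilon$, it belongs to $\cL_{t_i}(w_i+\zeta_1/\sqrt{t_i})$. By \eqref{EqFano} and \eqref{EqGGK},
\[
\mathsf H(Y_i\mid w_i)\le O(\epsilon r)+O_\gamma(1).
\]
Let $c_i$ be the point where $f_{Y_i}$ is minimal on $p+V_0$. By \eqref{EqCentre} and Lemma~\ref{LemNoise}(i), we have $t_i|\tilde P-c_i|^2\le\beta_i/\vartheta_i$. The estimator $\hat P_i=c_i+(\beta_i/\Psi_i)(w_i-c_i)$ is a function of $(w_i,Y_i)$. Since $c_i$ depends only on $P$, it is independent of the noise, and so
\[
t_i\,\EE|\tilde P-\hat P_i|^2\le\Bigl(\frac{\vartheta_i}{\Psi_i}\Bigr)^2\frac{\beta_i}{\vartheta_i}+\Bigl(\frac{\beta_i}{\Psi_i}\Bigr)^2=\frac{\beta_i}{\Psi_i}.
\]
Apply \eqref{EqChannel} to $\tilde P-\hat P_i$, conditionally on $(w_i,Y_i)$. This gives
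\begin{align*}
\mathsf I(P;w_{i+1})-\mathsf I(P;w_i)&\le\mathsf I(P;z_i\mid w_i)\le\mathsf H(Y_i\mid w_i)+\mathsf I(P;z_i\mid w_i,Y_i)\\
&\le\frac r2\cdot\frac{\gamma\beta_i}{\Psi_i}+O(\epsilon r)+O_\gamma(1).
\end{align*}
By \eqref{EqTelescope}, and since $K\epsilon=\gamma$,
\begin{equation}\label{EqInfo}
\mathsf I(P;w_K)\le\frac r2\log\frac{\theta_j}{\theta_m}+O(\gamma r)+O_\gamma(1).
\end{equation}

\medskip\noindent\textbf{Step 5: Conclusion.}
We have
\[
\log\#\Sigma=\mathsf H(P)\le\mathsf I(P;w_K)+\mathsf H(Y(P)\mid w_K)+\mathsf H(P\mid Y(P)).
\]
As $t_K=\rho^{-2}$ and $r_0$ is large, $|P-w_K|\le2\rho$ with probability at least $1-\gamma$. So the second term is $O(\gamma r)+O_\gamma(1)$, by \eqref{EqCluster} and \eqref{EqFano}.

For the third term, note that $P\in Y(P)^\circ$, and that $Y(P)$ has dimension $j<m$ and degree $O_\gamma(1)$. By Theorem~1.1$'$ in dimension $j$, with $\varepsilon=\gamma$, this term is at most
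\[
\frac r2\log\frac1{\theta_j}+\gamma r+O_\gamma(1+r_1).
\]
Adding \eqref{EqInfo}, we obtain \eqref{EqGoal}. \qed

\subsection{Arbitrary fields and cosets}\label{SubsecEnd}

\begin{proof}[Proof of Theorem 1.1$'$ for arbitrary $F$]
The set $X^\circ(F)\cap\Gamma$ is finite, so we may assume that $\Gamma$ is finitely generated. We use the specialization constructed in the proof of \cite[Lem.~7.3]{GGK} from theorems of Masser. It gives data over $\Qbar$ with the same dimensions and degrees. It is injective on $\Gamma$, carries $X^\circ(F)\cap\Gamma$ into the complement of the Ueno locus, and induces an isomorphism of endomorphism rings.

The last property implies that simple abelian subvarieties stay simple and keep their real N\'eron--Severi groups, nef cones and intersection forms. So $A_\kappa$ specializes into the corresponding subvariety of the special fiber. Hence neither $r$ nor $r_1$ increases, and the result over $\Qbar$ applies.
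\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
As before we may assume that $X$ generates $A$. It suffices to count the maximal cosets $x+B\subseteq X$ that meet $\Gamma$. By the degree estimates recalled in \cite[\S7.4]{GGK}, the number and the degrees of the $B$ that occur are bounded in terms of $g$ and $d$. The same holds for the degree of
\[
X_B=\{y\in A/B:\ \text{the fiber over $y$ is contained in }X\}
\]
with respect to a suitable polarization of $A/B$.

A maximal coset $x+B$ that meets $\Gamma$ corresponds to a point of the image $\Gamma_B$ of $\Gamma$ in $A/B$. By maximality, this point lies in $Z^\circ$ for some component $Z$ of $X_B$. We have $\dim Z\le m$ and $\rk\Gamma_B\le r$. Since $A_\kappa$ maps into $(A/B)_\kappa$, the image of $\Gamma_B$ modulo $(A/B)_\kappa$ has rank at most $r_1$. Applying Theorem~1.1$'$ to each of the boundedly many $Z$ finishes the proof.
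\end{proof}

\end{document}
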